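\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\De}{\,\mathrm d}
\newcommand{\vr}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\bL}{\overline\Lambda}

\title{An invariance principle for the membrane model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the random interface on $\Z^d$, $d\ge2$, with Hamiltonian $\sum_xV(\Delta\vr_x)$ and zero boundary conditions outside a Lipschitz domain. We prove that it rescales to the continuum membrane model for every even convex potential $V$, with no assumption of smoothness or strict convexity. The same holds for a large class of non-convex single-well potentials, under a second moment condition. Convergence takes place in the optimal range of Sobolev spaces and, given enough moments, in H\"older spaces in $d=2,3$. Evenness cannot be omitted: in every $d\ge2$ the invariance principle fails for some smooth, uniformly convex and centered potential. For potentials with $V''$ bounded above and away from zero, it is restored by subtracting the mean.
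\end{abstract}

\maketitle

\section{Introduction}

This article concerns the membrane model with a general potential. Let $\Lambda\subset\Z^d$ be finite, let $\partial\Lambda$ be its outer boundary and put $\bL=\Lambda\cup\partial\Lambda$. Given $V:\R\to(-\infty,\infty]$, the model is the random interface $\vr=(\vr_x)_{x\in\Z^d}$ with law
\begin{equation}\label{eq:model}
\prob_\Lambda(\mathrm d\vr)=\frac1{Z_\Lambda}\exp\Big(-\sum_{x\in\bL}V(\Delta\vr_x)\Big)\prod_{x\in\Lambda}\mathrm d\vr_x\prod_{x\notin\Lambda}\delta_0(\mathrm d\vr_x),
\qquad \Delta\vr_x=\sum_{y\sim x}(\vr_y-\vr_x).
\end{equation}
We normalise $V$ so that $\rho:=\e^{-V}$ is a probability density, and write $\sigma^2$ for its variance.

In $d=1$ the interface is the bridge of an integrated random walk with step law $\rho$ \cite{CD08}, and its scaling limit was studied by Caravenna and Deuschel \cite{CD09}. Donsker's theorem suggests the following \emph{invariance principle} in all dimensions: if $\rho$ is a reasonably regular centered density with finite variance, then $N^{(d-4)/2}\vr_{Nx}$ converges to $\sigma$ times the continuum membrane model.

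For quadratic $V$ this was proved by Cipriani, Dan and Hazra \cite{CDH}. They obtained uniform convergence on a cube in $d=2,3$, and convergence in Sobolev spaces of sufficiently negative order on smooth domains in $d\ge4$. De Nitti and Schweiger \cite{DS} extended the Gaussian result to Lipschitz domains and to the optimal Sobolev and H\"older exponents. General convex potentials appear among the open questions of \cite{CDH}. The best answer that we know of is due to Thoma \cite{Thoma}, who assumes that $V$ is even and $C^3$, with
\[
0<\inf V''\le\sup V''<\infty,\qquad\sup|V'''|<\infty .
\]
He proves uniform convergence on a cube in $d=2,3$ and, in all $d\ge2$, a Gaussian approximation with rates for the field tested against a sufficiently regular function.

More is known for gradient interfaces. Degenerate convex potentials were studied in \cite{MP,Dario}. Non-convex potentials were treated with mixtures of Gaussians in \cite{BS,Sellke}, and recently with mixtures of uniformly log-concave measures by Buchholz, Cotar and Schweiger \cite{BCS}.

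Our results are the following.
\begin{itemize}[label=$\spadesuit$,leftmargin=*]
\item The invariance principle holds for \emph{every even convex potential}, in all $d\ge2$, on every bounded Lipschitz domain and in $H^{-s}$ for all $s>(d-4)/2$ (Theorem~\ref{thm:even}). Examples are $|t|$, $t^4$ and the hard constraint $|\Delta\vr|\le1$. In $d=2,3$ we also obtain convergence in H\"older spaces, and hence the limit of the maximum (Corollary~\ref{cor:max}).
\item The same theorem covers many \emph{non-convex} potentials, among them all even single-well polynomials, $|t|^a$ with $0<a<1$, and the Student laws of finite variance. Convergence in Sobolev spaces needs only two moments of $\rho$.
\item \emph{Without evenness the invariance principle is false} in every $d\ge2$, even for a small smooth perturbation of the Gaussian potential. A boundary layer gives the rescaled field a mean of size at least $N^{d/2-1}$. If $V''$ is bounded above and away from zero, this mean is the only obstruction (Theorem~\ref{thm:odd}).
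\end{itemize}

As in \cite{Thoma}, we view $\eta=\Delta\vr$ as an i.i.d.\ field conditioned to be orthogonal to all discrete harmonic functions. Following \cite{BS,BCS}, we write $\rho$ as a mixture of log-concave functions. Away from the boundary only a small power of $N$ of the constraints matter, and a local limit theorem applies. It remains to show that the boundary layer does not fluctuate coherently. When $V''$ is allowed to vanish this is the main difficulty, since the Brascamp--Lieb inequality gives nothing. We replace that inequality by a criterion (Proposition~\ref{prop:criterion}) which only asks that the partition function grow when some of the potentials are widened.

We do not obtain rates of convergence, and we leave two questions open.
\begin{itemize}[leftmargin=*]
\item Does the invariance principle hold for all even potentials? Our proof covers neither potentials with several wells nor single-well potentials which violate both (A) and (B) below.
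\item Does the recentered field converge for every convex potential which is not even?
\end{itemize}

\subsection*{Structure of the paper}
Section~\ref{sec:even} treats even potentials. The variance bound needed for degenerate potentials is proved in Section~\ref{sec:var}. Section~\ref{sec:odd} treats potentials which are not even, and Appendix~\ref{app:llt} contains the local limit theorem.

\subsection*{Notation}
For points of $\Z^d$ or $\R^d$, $|x|$ is the maximum norm, and $B_r(x)$ is the corresponding closed ball in $\Z^d$. The Euclidean norm is $\|\cdot\|$. Brackets $(\cdot,\cdot)$ denote the Euclidean scalar product or the action of a distribution. The symbol $\Delta$ is the discrete Laplacian on lattice functions and the usual one on $\R^d$. The constants $c,C>0$ may change from line to line and never depend on $N$, which is always assumed large. The fundamental solution $\Gamma$ of the discrete Laplacian, $\Delta\Gamma=\delta_0$, satisfies \cite[Chapters 4 and 6]{LL}
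\begin{equation}\label{eq:green}
|\nabla^j\Gamma(x)|\le C_j(1+|x|)^{2-d-j}\qquad\text{for $j\ge1$, and also for $j=0$ if $d\ge3$.}
\end{equation}

\section{Convergence for even potentials}\label{sec:even}

\subsection{Description of the limiting field}
Let $D\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain. For $f\in C_c^\infty(\R^d)$ let $u_f\in H^2_0(D)$ be the weak solution of $\Delta^2u=f$ in $D$. The continuum membrane model $\Psi$ is the centered Gaussian random distribution on $\R^d$ with
\[
\var(\Psi,f)=\|\Delta u_f\|_{L^2}^2 .
\]
It belongs to $H^{-s}(\R^d)$ precisely when $s>(d-4)/2$, and it is continuous in $d=2,3$; see \cite{CDH,DS}.

\subsection{Discretisation set-up}
Fix $C_0>0$ and let $\Lambda=\Lambda_N\subset\Z^d$ be any set such that
\[
\{x\in\Z^d:\operatorname{dist}(x,\R^d\setminus ND)\ge C_0\}\subset\Lambda\subset N\overline D .
\]
This includes the discretisations used in \cite{CDH}. With $\Theta(z)=\prod_i(1-|z_i|)_+$, the rescaled field is
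\[
\psi_N(z):=N^{\frac{d-4}2}\sum_x\vr_x\,\Theta(Nz-x),\qquad z\in\R^d .
\]
In this section $V$ is even and non-decreasing on $[0,\infty)$, so $\rho$ is bounded. We assume one of the following conditions, in both of which the value $+\infty$ is allowed.
\begin{enumerate}[label=(\Alph*)]
\item $V$ is convex on $[-t_0,t_0]$ and on $[t_1,\infty)$, for some $t_0,t_1>0$.
\item $V(t)-c\log(1+t^2)$ is non-decreasing on $[0,\infty)$, for some $c>0$.
\end{enumerate}
Every even convex potential satisfies (A). Under (A) all moments of $\rho$ are finite.

\begin{theorem}[Scaling limit for even potentials]\label{thm:even}
Let $d\ge2$. Let $V$ be even and non-decreasing on $[0,\infty)$, with $\sigma^2<\infty$, and assume \textup{(A)} or \textup{(B)}. Then $\psi_N$ converges in distribution to $\sigma\Psi$ in $H^{-s}(\R^d)$ for every real $s>(d-4)/2$.

If moreover $d\in\{2,3\}$ and $\rho$ has a finite moment of order $p>2d/(4-d)$, then the convergence holds in $C^\alpha(\R^d)$ for $0\le\alpha<(4-d)/2-d/p$.
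\end{theorem}

The interpolation attains its maximum at a lattice point, so the continuous mapping theorem gives the following.

\begin{corollary}\label{cor:max}
Under the assumptions of the second part of Theorem~\ref{thm:even}, $N^{(d-4)/2}\max_{x\in\Z^d}\vr_x$ converges in distribution to $\sigma\max_{\overline D}\Psi$.
\end{corollary}

\subsection{Reduction to log-concave measures}
We use Pr\'ekopa's theorem, which says that marginals of log-concave functions are log-concave, and the following classical results. A general reference is \cite{BGVV}.

\begin{fact}\label{fact}
Let $X$ be a log-concave random vector in $\R^n$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If its density is $\e^{-(x,Ax)/2}$ times a log-concave function, with $A>0$, then $\var f(X)\le\E(\nabla f,A^{-1}\nabla f)$ \cite{BL}. In general $\var f(X)\le C\,\E\|X\|^2\,\E\|\nabla f\|^2$ \cite{KLS,Bobkov}.
\item The $L^p$ norm of any seminorm of $X$ is at most $C_p$ times its median (Borell's lemma).
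\item If $n=1$ and the density attains its maximum $M$ at $m$, then it is at most $CM\e^{-cM|s-m|}$ at $s$, and $\var X$ is comparable to $M^{-2}$.
\item If $\E X=0$, then $\prob(X\in\lambda B)\ge(\lambda/\e)^n\,\prob(X\in B)$ for all Borel sets $B$ and $\lambda\in(0,1)$.
\end{enumerate}
\end{fact}

Item (iv) follows from Fradelizi's inequality $f(0)\ge\e^{-n}\sup f$ for the density of $X$ on the span of its support \cite{Fra}, which gives $f(\lambda x)\ge\e^{-n}f(x)$.

A \emph{kernel} is an even log-concave function $k$ on $\R$ with $k(0)=1$ and $0<\int k<\infty$. Let $\tau(k)$ be the standard deviation of the density $k/\int k$. Then $\int k$ is comparable to $\tau(k)$, and $k\ge c$ on $[-c\tau(k),c\tau(k)]$. We shall also use the following remark.
\begin{equation}\label{eq:peak}
\parbox{0.84\textwidth}{If the density of $X$ is $k(x_1)$ times an even log-concave function, then $|X_1|$ is stochastically smaller than it is under $k/\int k$.}
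\end{equation}
Indeed, the density of $X_1$ is $k$ times a non-increasing function of $|x_1|$.

Write $\eta=\Delta\vr$. The map $\vr\mapsto\eta|_\Lambda$ is a bijection of $\R^\Lambda$. For a family of kernels $\bk=(k_x)_{x\in\bL}$, let $\prob_\bk$ be the law on $\R^\Lambda$ with density proportional to $\prod_{x\in\bL}k_x(\eta_x)$, and put $\tau_x=\tau(k_x)$. Let $p\ge2$. We call a sequence of random families $\bk$, one for each $N$, \emph{admissible} if it has the following properties.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item Uniformly in $N$ and $x$, $\E\tau_x^p\le C$, and $\E[1+\tau_x^2;\ \tau_x\notin[A^{-1},A]]\to0$ as $A\to\infty$.
\item For all $g$, $\E_\bk(\eta,g)^2\le C\lambda_N\sum_x(1+\tau_x^2)g_x^2$. Here either $\lambda_N=1$, or $\lambda_N=\log^3N$ and $c\le\tau_x\le C$ for all $x$.
\item For some $\tau_0>0$, with probability tending to one, every connected component of $\{x:\tau_x<\tau_0\}$ has at most $\log^2N$ sites.
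\item The law of $(\tau_x)_{x\in\Lambda}$ is at most $\exp(CN^{d-1}\log N)$ times the law of i.i.d.\ copies of a fixed variable $\tau_*>0$ with $\E\tau_*^2=\sigma^2$.
\end{enumerate}
The \emph{annealed field} is obtained by sampling $\bk$ and then sampling $\vr$ from $\prob_\bk$. Theorem~\ref{thm:even} follows from the next two statements.

\begin{proposition}\label{prop:general}
The conclusions of Theorem~\ref{thm:even} hold for the annealed field of any admissible sequence, where $p$ is the exponent in \textup{(K1)}.
\end{proposition}

\begin{lemma}\label{lem:mixture}
Let $V$ be as in Theorem~\ref{thm:even}, and let $\rho$ have a finite moment of order $p\ge2$. Then \eqref{eq:model} is the annealed field of an admissible sequence.
\end{lemma}

\begin{proof}
We first write $\rho=\int k\,\pi(\mathrm dk)$ almost everywhere, for a measure $\pi$ on kernels.

\emph{Case} (A). Decrease $t_0$ so that $V$ is finite and continuous on $[-t_0,t_0]$. Increase $t_1>t_0$ so that either $\rho(t_1)=0$, or $V$ is finite, continuous and strictly increasing on $[t_1,\infty)$. Then
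\[
\rho=(\rho-\rho(t_0))_++\big(\rho\wedge\rho(t_0)-\rho\wedge\rho(t_1)\big)+\rho\wedge\rho(t_1).
\]
The first term is log-concave, because $u\mapsto\log(\e^u-\rho(t_0))$ is concave and increasing. The last term is also log-concave. Unless they vanish, these terms are multiples of kernels, to which we assign the \emph{widths} $a=t_0$ and $a=t_1$. The middle term is a mixture of the kernels $\one_{[-a,a]}$ with widths $a\in[t_0,t_1]$. All these kernels satisfy $c\le\tau(k)\le C$ and, for each $\delta\in(0,1/4]$,
\begin{equation}\label{eq:width}
k(t)\ge c_\delta\ \text{ for }|t|\le(1-\delta)a,\qquad k(t/2)^2-k(t)\ge c_\delta\ \text{ for }(1+\delta)a\le|t|\le\tfrac32a .
\end{equation}

\emph{Case} (B). Put $r=1+t^2$. After decreasing $c$, the function $r^c\rho$ decreases to zero, so $\rho$ is a mixture of the functions $r^{-c}\one_{r\le B}$. With $\vartheta=c/(1+c)$, direct integration gives, for $r\le B$,
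\[
r^{-c}=(1+c)B^{-c}\Big(1-\frac{\vartheta r}B\Big)+\frac{c(1+c)^2}{1+2c}\int_r^B\Big(1-\frac{\vartheta r}b\Big)\Big(b^{-c}-\frac{b^{1+c}}{B^{1+2c}}\Big)\frac{\mathrm db}b .
\]
Hence $\rho$ is a mixture of kernels proportional to $\big(1-\vartheta\frac{1+t^2}{1+a^2}\big)\one_{|t|\le a}$, with $a>0$. For these, $\tau(k)$ is comparable to $a$, and $(-\log k)''\ge2\vartheta/(1+a^2)$ on $(-a,a)$.

In both cases we give $(\bk,\vr)$ the law proportional to $\prod_xk_x(\eta_x)\pi(\mathrm dk_x)\De\vr$. Its $\vr$-marginal is \eqref{eq:model}. Property (K2) follows from Fact~\ref{fact}(i) in case (B), and from Theorem~\ref{thm:var} below in case (A).

Given the other kernels, $k_x$ has law $(\int kJ)\,\pi(\mathrm dk)/\int\rho J$ for some kernel $J$, by Pr\'ekopa's theorem. Now $\int kJ\le(1+\int k)\min(1,\int J)$ and $\int\rho J\ge c\min(1,\int J)$. So this conditional law is bounded by the fixed measure $\pi^*=C(1+\int k)\pi$. The mass of $\pi$ is at most $\rho(0)$, and $\int\tau(k)^p(\int k)\De\pi\le\int|t|^p\rho$. Therefore $\int(1+\tau(k)^p)\De\pi^*<\infty$, which gives (K1). If $\tau_0$ is small, so is $\pi^*(\tau(k)<\tau_0)$. The set $\{\tau_x<\tau_0\}$ is then dominated by a Bernoulli field of small density, and (K3) follows by counting connected sets.

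Finally, compare the law of $(k_x,\eta_x)_{x\in\Lambda}$ with the product of the laws $k(t)\pi(\mathrm dk)\De t$. The density is $\prod_{z\in\partial\Lambda}\rho(\eta_z)$ divided by its expectation under the product law. Here $\eta_z=-\sum_{x\in\Lambda}H(x,z)\eta_x$, where $H$ is the harmonic measure of $\Lambda$. Under the product law, $\max_z|\eta_z|\le CN^d$ with probability at least $1/2$. Apply Fact~\ref{fact}(iv) to $(\eta_z)_{z\in\partial\Lambda}$, conditionally on the kernels. It shows that $\max_z|\eta_z|\le c$ with probability at least $\exp(-CN^{d-1}\log N)$. Since $\rho$ is bounded, and bounded below near $0$, this proves (K4).
\end{proof}

\subsection{Gaussian approximation in the bulk}
For the rest of this section we fix an admissible sequence. Put $\eps=1/(10d)$, $n_0=100d^2$ and $L=\lfloor N^{1-2\eps}\rfloor$. Partition $\Z^d$ into cubes of side $L$, and keep those at distance at least $N^{1-\eps}$ from $\Z^d\setminus\Lambda$. Their union $\Lambda^\circ$ satisfies $|\bL\setminus\Lambda^\circ|\le CN^{d-\eps}$. Let $\mathcal P$ be the space of functions on $\Lambda^\circ$ which are polynomials of degree at most $n_0$ on each cube, and let
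\[
S=\{x\in\Lambda^\circ:1/\log N\le\tau_x\le\log N\}.
\]
Let $G_N$ be the intersection of the event in (K3) with the event that
\begin{equation}\label{eq:lln}
\Big|\sum_{x\in Q}(\tau_x^2\one_S(x)-\sigma^2)q(x)\Big|\le\epsilon_NL^d\max_Q|q|
\end{equation}
for all our cubes $Q$ and all polynomials $q$ of degree at most $2n_0$. For a suitable deterministic sequence $\epsilon_N\to0$ we have $\prob(G_N)\to1$. Indeed, it suffices to consider finitely many monomials on each cube. For i.i.d.\ variables, Hoeffding's inequality bounds the probability of failure by $\exp(-cL^d/\log^6N)$, and this outweighs the factor in (K4).

\begin{proposition}\label{prop:bulk}
The following statements hold uniformly in $\bk\in G_N$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\E_\bk(\eta,q\one_S)^2\le C\|q\|^2$ for all $q\in\mathcal P$.
\item Let $0\ne u\in C_c^\infty(D)$ and $g=\Delta[N^2u(\cdot/N)]$. There is $q\in\mathcal P$ with $\max_{\Lambda^\circ}|\sigma^2q-g|\to0$ such that the law of $N^{-d/2}(\eta,\sigma^2q\one_S)$ under $\prob_\bk$ converges to $\mathcal N(0,\sigma^2\|\Delta u\|_{L^2}^2)$.
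\end{enumerate}
\end{proposition}

\begin{proof}
Let $F=\{\tau q\one_S:q\in\mathcal P\}\subset\R^S$, where products are pointwise, and let $R=N^{2\eps d}=N^{1/5}$. Then $\dim F\le CR$. By \eqref{eq:lln}, $\sum_{Q\cap S}\tau_x^2q(x)^2$ is comparable to $L^d\max_Qq^2$ for $q\in\mathcal P$. Hence $\|\tau q\one_S\|\le C\|q\|$, and
\begin{equation}\label{eq:deloc}
\max_x|f_x|\le CL^{-d/2}\log N\,\|f\|\le N^{-1/2}\|f\|,\qquad f\in F .
\end{equation}
For (b), define $q\in\mathcal P$ by requiring $\tau^2q\one_S-g\perp\mathcal P$. On each cube $g$ is constant up to $o(1)$, so \eqref{eq:lln} gives $\max|\sigma^2q-g|\to0$. It follows that
\[
\|\tau q\one_S\|^2=(g,q)=(\sigma^{-2}\|\Delta u\|_{L^2}^2+o(1))N^d.
\]
Let $e$ be the unit vector in the direction of $\tau q\one_S$. For (a), put $e=0$. In both cases let $P$ be the orthogonal projection of $\R^S$ onto $F\cap e^\perp$, and set $\Pi\xi=\tau P(\xi/\tau)$.

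The density of $\eta|_S$ is proportional to
\[
f(\xi)=J(\xi)\prod_{x\in S}k_x(\xi_x),\qquad J(\xi)=\int\prod_{y\in\bL\setminus S}k_y(\eta_y)\prod_{y\in\Lambda\setminus S}\mathrm d\eta_y\quad(\text{with }\eta|_S=\xi).
\]
The function $J$ is bounded, even and log-concave. We compare $f$ with $\tilde f(\xi)=J(\Pi\xi)\prod_{S}k_x(\xi_x)$.

\emph{Step 1: stability of $J$.} Let $U$ consist of the $\frac12N^{1-\eps}$-neighbourhood of $\Lambda^\circ$ and of all components of $\{\tau_x<\tau_0\}$ which meet it or are adjacent to it. Then $U\subset\Lambda$, and $\tau_z\ge\tau_0$ on $\partial U$. Call $\zeta\in\R^S$ \emph{negligible} if $|(\zeta,h)|\le N^{-3d}$ for every $h$ with $|h|\le1$ which is harmonic in $U$.

Given such a $\zeta$, extend it by zero and solve $\Delta\beta=\zeta$ in $U$, with $\beta=0$ outside $U$. Testing $\Delta\beta$ against the harmonic measure of $U$ gives $|\Delta\beta|\le N^{-3d}$ on $\partial U$. Put $\kappa=N^{-2d}$ and consider the map $\vr\mapsto(1-\kappa)\vr+\beta$. For $y\notin S\cup\partial U$ it does not decrease $k_y(\eta_y)$. For $y\in\partial U$, log-concavity gives
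\[
k_y\big((1-\kappa)\eta_y+\Delta\beta_y\big)\ge k_y(\eta_y)^{1-\kappa}k_y(\Delta\beta_y/\kappa)^\kappa\ge c^\kappa k_y(\eta_y).
\]
The Jacobian is $1-o(1)$. Therefore
\begin{equation}\label{eq:stable}
J((1-\kappa)\xi+\zeta)\ge(1-o(1))J(\xi)\qquad\text{for all $\xi$ and all negligible $\zeta$.}
\end{equation}

\emph{Step 2: replacing $f$ by $\tilde f$.} Let $\mathcal B=\{\xi:|\xi_x|\le N\tau_x\text{ for all }x\in S\}$. By \eqref{eq:peak} and Fact~\ref{fact}(iii), $\mathcal B$ carries a fraction $1-o(1)$ of the mass of both $f$ and $\tilde f$. For $\xi\in\mathcal B$ we have
\[
\xi-\Pi\xi=\tau(1-P_F)(\xi/\tau)+(\xi/\tau,e)\,\tau e,
\]
where $P_F$ projects onto $F$. This is the sum of a vector orthogonal to $\mathcal P$, of $\ell^1$ norm at most $N^{3d}$, and, in case (b), a multiple of $g$.

Let $h$ be harmonic in $U$ with $|h|\le1$. Then $(g,h)=0$. By the interior difference estimates for harmonic functions \cite[Section 6.3]{LL} and the discrete Taylor formula, $h$ is uniformly within $C(L/N^{1-\eps})^{n_0}\le CN^{-10d}$ of an element of $\mathcal P$ on $\Lambda^\circ$. So $\xi-\Pi\xi$ is negligible. Now \eqref{eq:stable} gives, on $\mathcal B$,
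\[
\tilde f((1-\kappa)\xi)\ge(1-o(1))f(\xi),\qquad f((1-\kappa)\xi)\ge(1-o(1))\tilde f(\xi).
\]
Thus $\int\tilde f/\int f\to1$, and the law of $(1-\kappa)\eta|_S$ is within $o(1)$ of $\tilde f/\int\tilde f$ in total variation.

\emph{Step 3: the local limit theorem.} Under $\tilde f/\int\tilde f$, the vector $Y=P_F(\xi/\tau)$ has density proportional to $\mathfrak p(y)J(\tau Py)$. Here $\mathfrak p$ is the density of the projection onto $F$ of independent, even, log-concave variables of unit variance. Let $\mathfrak g$ be the standard Gaussian density on $F$. By \eqref{eq:deloc} and Lemma~\ref{lem:llt}, $\mathfrak p=(1+o(1))\mathfrak g$ on the ball of radius $R$. By log-concavity, $\mathfrak p(y)\le\mathfrak p(0)\e^{-R\|y\|/4}$ outside this ball.

In polar coordinates, on every ray, only a fraction $o(1)$ of the mass of $\mathfrak p$ or $\mathfrak g$ therefore lies beyond $R$. This remains true after multiplication by $J(\tau Py)$, which is non-increasing along rays. Hence the law of $Y$ is within $o(1)$, in total variation, of the law proportional to $\mathfrak g(y)J(\tau Py)$.

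Under the latter law, $(y,e)$ is a standard Gaussian in case (b), which proves (b). Also $\E(y,v)^2\le\|v\|^2$ for all $v\in F$, by Fact~\ref{fact}(i). So under $\prob_\bk$ the median of $|(\eta/\tau,v)|$ is at most $3\|v\|$, and Fact~\ref{fact}(ii) proves (a).
\end{proof}

For a function $g$ on $\bL$, let $\bar g$ equal the average of $g$ on each cube and vanish outside $\Lambda^\circ$. Write $g=\bar g\one_S+\bar g\one_{\Lambda^\circ\setminus S}+(g-\bar g)$. We apply Proposition~\ref{prop:bulk}(a) to the first term and (K2) to the other two, noting that $S=\Lambda^\circ$ when $\lambda_N\neq1$. Fact~\ref{fact}(ii), (K1) and Minkowski's inequality then give
\begin{equation}\label{eq:moment}
\E\big[|(\eta,g)|^p;G_N\big]^{1/p}\le C\|g\|+C(\log N)^{3/2}\|g-\bar g\| .
\end{equation}

\subsection{Proof of the scaling limit (Proposition~\ref{prop:general})}
Since $\prob(G_N)\to1$, we may work on $G_N$. We prove tightness first and then identify the limit.

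\subsubsection{Tightness and H\"older continuity}
Let
\[
\omega(\theta)=\frac{\|\theta\|^2}{\sum_i4\sin^2(\theta_i/2)}\prod_i\frac{4\sin^2(\theta_i/2)}{\theta_i^2}.
\]
Keeping only the factor with the largest $|\theta_i|$ shows that $0\le\omega\le d$. Also $\omega(\theta)=1+O(\|\theta\|^2)$. For almost every $\xi$, the Fourier transform of $\psi_N$ is
\begin{equation}\label{eq:fourier}
\widehat\psi_N(\xi)=-\|\xi\|^{-2}\omega(\xi/N)\,N^{-d/2}\sum_x\eta_x\e^{-i(\xi,x)/N}.
\end{equation}
For $g_x=\e^{-i(\xi,x)/N}$ we have $\|g-\bar g\|\le CN^{d/2}\min(1,N^{-\eps/2}+\|\xi\|N^{-2\eps})$. Treating $\|\xi\|\le N^\eps$ and $\|\xi\|>N^\eps$ separately in \eqref{eq:moment}, we obtain
\[
\E\big[|\widehat\psi_N(\xi)|^2;G_N\big]\le C\|\xi\|^{-4}\log^3(2+\|\xi\|).
\]
Hence $\int_{\|\xi\|\ge1}\|\xi\|^{-2s}|\widehat\psi_N|^2\De\xi$ is bounded in probability for every $s>(d-4)/2$. On distributions supported in a fixed ball, this integral is equivalent to the squared $H^{-s}$ norm. This follows by compactness, because an entire function vanishing for $\|\xi\|\ge1$ is zero. Rellich's theorem now gives tightness in $H^{-s}$ for every $s>(d-4)/2$.

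Next let $d\in\{2,3\}$. Take $x,y$ in a box of side $CN$ containing $\bL$, and put $r=|x-y|$. Then $\vr_x-\vr_y=(\eta,g)$, where $g$ is the restriction of $\Gamma(x-\cdot)-\Gamma(y-\cdot)$ to $\bL$. From \eqref{eq:green},
\[
\|g\|^2\le Cr^{4-d}\log(CN/r),\qquad\|g-\bar g\|^2\le\min\big(\|g\|^2,\,CN^{4-d-\eps/4}\big).
\]
In the last bound, the cubes contribute $O(L^{4-d}\log^2N)$ and the set $\bL\setminus\Lambda^\circ$ contributes $O(|\bL\setminus\Lambda^\circ|^{(4-d)/d}\log^2N)$. By \eqref{eq:moment}, for every $\alpha<(4-d)/2$,
\[
\E\big[|\psi_N(z)-\psi_N(z')|^p;G_N\big]\le C|z-z'|^{\alpha p}.
\]
This holds first for $z,z'\in N^{-1}\Z^d$, and then for all $z,z'$ because $\psi_N$ is the multilinear interpolation. Kolmogorov's criterion gives tightness in $C^\alpha$ for all $\alpha<(4-d)/2-d/p$.

\subsubsection{Convergence of the marginals}
For $v\in C_c^\infty(\R^d)$, formula \eqref{eq:fourier} gives
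\begin{equation}\label{eq:pair}
(\psi_N,\Delta v)=N^{-d/2}(\eta,v_N),\qquad v_N(x)=v(x/N)+O(N^{-2})\ \text{ uniformly in }x,
\end{equation}
with $v_N$ deterministic. Let $\psi$ be a subsequential limit of $\psi_N$, and put $W(v)=(\psi,\Delta v)$. By \eqref{eq:moment} and Fatou's lemma, $\E W(v)^2\le C\|v\|_{L^2(D)}^2$. So $W$ extends to a bounded linear map from $L^2(D)$ to $L^2(\prob)$.

Let $u,g,q$ be as in Proposition~\ref{prop:bulk}(b), and write
\[
g-\sigma^2q\one_S=(g-\bar g)+\bar g\one_{\Lambda^\circ\setminus S}+(\bar g-\sigma^2q)\one_S .
\]
On $G_N$, the scalar product of $\eta$ with each term on the right has second moment $o(N^d)$. For the first two terms this follows from (K1) and (K2), and for the third from Proposition~\ref{prop:bulk}(a). Moreover $g-(\Delta u)_N=O(N^{-2})$. Therefore $W(\Delta u)\sim\mathcal N(0,\sigma^2\|\Delta u\|_{L^2}^2)$. By density this holds for all $u\in H_0^2(D)$.

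Since $\psi$ is supported in $\overline D$, we have $W(h)=0$ whenever $h\in C_c^\infty(\R^d)$ is harmonic near $\overline D$. These functions are dense in the orthogonal complement of $\Delta H_0^2(D)$ in $L^2(D)$. Indeed, if $w\in L^2(D)$ is orthogonal to all of them, then its Newtonian potential lies in $H^2(\R^d)$ and vanishes outside $\overline D$. As $D$ is Lipschitz, the potential belongs to $H_0^2(D)$.

Finally let $f\in C_c^\infty(\R^d)$, and choose $v\in C_c^\infty(\R^d)$ with $\Delta v=f$ near $\overline D$. Then $v-\Delta u_f\perp\Delta H_0^2(D)$. Hence $(\psi,f)=W(v)=W(\Delta u_f)$ has the law of $\sigma(\Psi,f)$. This identifies $\psi$ and proves Proposition~\ref{prop:general}.\qed

\section{Variance bound without strict convexity}\label{sec:var}

This section supplies (K2) in case (A). It uses nothing from Section~\ref{sec:even} apart from the definitions, Fact~\ref{fact} and \eqref{eq:peak}.

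\begin{theorem}\label{thm:var}
Suppose that each kernel $k_x$ has $\tau_x\le C$ and satisfies \eqref{eq:width} with a width $a_x\in[t_0,t_1]$. Then $\E_\bk(\eta,g)^2\le C\log^3N\,\|g\|^2$ for all $g\in\R^{\bL}$.
\end{theorem}

We first prove a general criterion. We then apply it to the sites at which a local move can reach the curved part of the potential. Finally we show that these sites control all the others.

\subsection{A criterion for log-concave measures}

\begin{lemma}\label{lem:hardy}
Let $X$ have density $\e^{-\Phi}$ on $\R^n$, where $\Phi$ is smooth with bounded Hessian and $\nabla^2\Phi\ge t\,\mathrm{Id}$ for some $t>0$. Let $W$ be a smooth convex function on $\R$ such that $\Phi(x)-W(x_1)$ is convex. Let $m$ be the mode of $X_1$, and suppose that
\begin{equation}\label{eq:alpha}
\alpha:=\E\big[W(m)-W(X_1)+(X_1-m)W'(X_1)\big]\ge\alpha_0>0 .
\end{equation}
Then $\E f^2\le C(\alpha_0)\,t^{-1}\,\E\big[\|\nabla f\|^2+W''(X_1)f^2\big]$ for all smooth $f$.
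\end{lemma}

\begin{proof}
Let $w=\e^{-U}$ be the density of $X_1$. Put $M=w(m)$ and $\bar f(s)=\E[f\mid X_1=s]$. By Fact~\ref{fact}, $M^2\ge ct$. By Pr\'ekopa's theorem $U-W$ is convex, so $|W'(s)-W'(m)|\le|U'(s)|$.

Let $I=\{w\ge\kappa M\}$, with $\kappa>0$ small. Convexity of $W$ gives
\[
\alpha\le\E\big[(X_1-m)(W'(X_1)-W'(m))\big]\le\frac CM\int_IW''+\int_{I^c}(s-m)U'(s)w(s)\De s .
\]
By integration by parts and Fact~\ref{fact}(iii), the last integral and $\prob(X_1\notin I)$ are $O(\kappa\log(1/\kappa))$. We can thus fix $\kappa=\kappa(\alpha_0)$ such that $\int_IW''\ge cM$ and $\prob(X_1\in I)\ge1/2$. If $s_0$ minimises $\bar f^2$ on $I$, then
\begin{equation}\label{eq:h1}
\E[W''(X_1)f^2]\ge\kappa M\bar f(s_0)^2\int_IW''\ge ct\,\bar f(s_0)^2 .
\end{equation}
The set of $s\in I$ with $|s-s_0|\ge1/(8M)$ has probability at least $1/4$. It therefore contains a point $s_1$ with
\begin{equation}\label{eq:h2}
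|\bar f(s_1)-\E f|^2\le4\var f\le4t^{-1}\E\|\nabla f\|^2 .
\end{equation}

It remains to compare $\bar f(s_0)$ with $\bar f(s_1)$. We use the displacement interpolation familiar from the transport proof of the Pr\'ekopa--Leindler inequality \cite{McCann}. Couple the conditional laws of $X$ given $X_1=s_0$ and given $X_1=s_1$ by the Knothe map $T$, obtaining $Z_0$ and $Z_1$. Let $Z_\lambda=(1-\lambda)Z_0+\lambda Z_1$, and let $q_\lambda$ be its density on the hyperplane containing it. The matrix $\nabla T$ is triangular with positive diagonal, so $\det((1-\lambda)\mathrm{Id}+\lambda\nabla T)\ge(\det\nabla T)^\lambda$. Hence
\[
q_\lambda(Z_\lambda)\le q_0(Z_0)^{1-\lambda}q_1(Z_1)^\lambda\le\frac1{\kappa M}\exp\Big(-\Phi(Z_\lambda)-\frac{t\lambda(1-\lambda)}2\|Z_1-Z_0\|^2\Big).
\]
Taking $\lambda=1/2$ and using $w\le M$, we get $\E\exp(t\|Z_1-Z_0\|^2/8)\le1/\kappa$. So $\E\|Z_1-Z_0\|^2\le C/t$. The same display gives $q_\lambda\le\e^{-\Phi}/(\kappa M)$, and therefore
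\[
|\bar f(s_1)-\bar f(s_0)|^2\le\E\|Z_1-Z_0\|^2\int_0^1\E\|\nabla f(Z_\lambda)\|^2\De\lambda\le\frac Ct\cdot\frac{\E\|\nabla f\|^2}{\kappa M|s_1-s_0|}.
\]
Together with \eqref{eq:h1} and \eqref{eq:h2}, this bounds $(\E f)^2+\var f$ as claimed.
\end{proof}

For a kernel $k$ and $\epsilon\in\{-1,0,1\}$, define $k^\epsilon(s)=k(s/2)^2$ if $\epsilon s>0$, and $k^\epsilon(s)=k(s)$ otherwise. Thus $k^{\pm1}\ge k$ is $k$ widened on one side.

\begin{proposition}\label{prop:criterion}
Let $k_1,\dots,k_n$ be kernels, and let $J$ be a bounded even log-concave function on $\R^n$. Let $X$ have density $Z^{-1}J(x)\prod_ik_i(x_i)$. For $\epsilon\in\{-1,0,1\}^n$ put
\[
Z^\epsilon(y,t)=\int\e^{(y,x)-t\|x\|^2/2}J(x)\prod_ik_i^{\epsilon_i}(x_i)\De x .
\]
Suppose that, for some $\gamma,K>0$, we have $\E\|X\|^2\le Kn$ and
\begin{equation}\label{eq:gain}
\log\frac{Z^\epsilon(y,t)}Z\ge\sum_{i:\,\epsilon_i\ne0}(\gamma-K|y_i|)-Ktn\qquad\text{for all }\epsilon,\ y\in\R^n,\ t\in(0,1].
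\end{equation}
Then $\E(g,X)^2\le C(\gamma,K)\,n\log^2(n+1)\max_ig_i^2$ for all $g\in\R^n$.
\end{proposition}

\begin{proof}
We use Eldan's localisation \cite{Eldan} at finitely many times. Let $t\in\{2^{-j}:0\le j\le j_0\}$, where $j_0=\lceil\log_2n\rceil$. Put $Y_t=tX+\sqrt t\,\xi$, with $\xi$ an independent standard Gaussian vector. Given $Y_t=y$, the law $\nu_{y,t}$ of $X$ is its original law tilted by $\e^{(y,x)-t\|x\|^2/2}$.

\emph{Step 1: the gain survives the tilt.} Let $|\epsilon|$ be the number of non-zero entries of $\epsilon$, and set
\[
\mathcal D_t(y)=\max_\epsilon\Big(\frac{3\gamma}4|\epsilon|-\log\frac{Z^\epsilon(y,t)}{Z^0(y,t)}\Big)\in[0,\gamma n].
\]
By \eqref{eq:gain}, $\mathcal D_t(y)\le K^2\|y\|^2/\gamma+Ktn+\log(Z^0(y,t)/Z)$. The ratio $Z^0(y,t)/Z$ is the density of $Y_t$ with respect to $\mathcal N(0,t\,\mathrm{Id})$. Convexity of relative entropy gives $\E\log(Z^0(Y_t,t)/Z)\le t\,\E\|X\|^2/2$. Thus
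\begin{equation}\label{eq:defect}
\E\mathcal D_t(Y_t)\le Ctn,\qquad\E\|X\|^2\le Cn .
\end{equation}

From now on only \eqref{eq:defect} is used. Convolve $J$ and the $k_i$ with a Gaussian of small variance $\kappa$, multiply each $k_i$ by $\e^{-\kappa s^2}$, and renormalise. As $\kappa\to0$, the variance of $(g,X)$ converges, $\mathcal D_t$ converges pointwise, and the law of $Y_t$ converges in total variation. So \eqref{eq:defect} persists with twice the constants. We may therefore assume that $W_i=-\log k_i$ and $-\log J$ are smooth with bounded second derivatives, and that $\inf W_i''>0$.

\emph{Step 2: few coordinates are bad.} Let $m_i$ be the mode of $X_i$ under $\nu_{y,t}$, and let $\alpha_i$ be the quantity \eqref{eq:alpha} for $X_i$ and $W_i$ under this law. Call $i$ \emph{bad} if $\alpha_i<\gamma/2$, and let $I$ be the set of bad indices. For $i\in I$ replace $W_i$ by
\[
W_i^\lambda(s)=\lambda W_i\Big(m_i+\frac{s-m_i}\lambda\Big)-(\lambda-1)W_i(m_i),\qquad\lambda\ge1,
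\]
and let $\mathcal F(\lambda)$ be the logarithm of the resulting tilted partition function. The function $W_i^\lambda(s)$ is jointly convex in $(\lambda,s)$, so $\mathcal F$ is concave by Pr\'ekopa's theorem. Hence
\[
\mathcal F(2)-\mathcal F(1)\le\mathcal F'(1)=\sum_{i\in I}\alpha_i\le\gamma|I|/2 .
\]
By convexity, $W_i^2(s)=2W_i((s+m_i)/2)-W_i(m_i)$ is at most $W_i(s)$, and it does not increase as $m_i$ moves away from $s$. In particular it is at most $2W_i(s/2)$ when $sm_i\le0$. So $\mathcal F(2)\ge\log Z^\epsilon(y,t)$ for some $\epsilon$ whose support is $I$. It follows that $|I|\le4\mathcal D_t(y)/\gamma$.

Let $A_{i,j}$ be the event that $i$ is bad for $t=2^{-j}$ and $y=Y_t$, and let $A_{i,-1}$ be the sure event. By \eqref{eq:defect},
\begin{equation}\label{eq:bad}
\sum_i\prob(A_{i,j})\le C2^{-j}n,\qquad-1\le j\le j_0 .
\end{equation}

\emph{Step 3: the Helffer--Sj\"ostrand equation} \cite{HS}. Put $Q_i(f)=\E[\|\nabla f\|^2+W_i''(X_i)f^2]$. Lemma~\ref{lem:hardy}, applied to $\nu_{y,t}$, gives $\E[f(X)^2;A_{i,j}^c]\le C2^jQ_i(f)$. Splitting according to the first $j$ for which $i$ is not bad, we obtain
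\begin{equation}\label{eq:split}
\E|f|\le C\sum_{j=0}^{j_0}\big(2^j\prob(A_{i,j-1})Q_i(f)\big)^{1/2}+\big(\prob(A_{i,j_0})\,\E f^2\big)^{1/2}.
\end{equation}
Let $\e^{-\Phi}$ be the density of $X$ and let $v=\E(g,X)^2$. Solve $-\Delta u+(\nabla\Phi,\nabla u)=(g,x)$ on $\R^n$. Integration by parts, Bochner's identity and Fact~\ref{fact}(i) give, respectively,
\[
v=\E(g,\nabla u),\qquad\sum_iQ_i(\partial_iu)\le\E\big[\|\nabla^2u\|_{\mathrm{HS}}^2+(\nabla u,\nabla^2\Phi\,\nabla u)\big]=v,\qquad\E\|\nabla u\|^2\le Cnv .
\]
Apply \eqref{eq:split} to $f=\partial_iu$ and sum over $i$. By the Cauchy--Schwarz inequality and \eqref{eq:bad}, $\sum_i\E|\partial_iu|\le C(j_0+1)\sqrt{nv}$. Hence $v\le C(j_0+1)\sqrt{nv}\,\max_i|g_i|$.
\end{proof}

\subsection{Active sites}
For $x\in\bL$, let $[x]$ be the set of $y\in\bL$ such that the linear forms $\beta\mapsto\Delta\beta_y$ and $\beta\mapsto\Delta\beta_x$ on $\R^\Lambda$ are proportional. Then $[x]\subset B_2(x)$. Non-trivial classes occur, for example, at the corners of a box.

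Let $R\ge2$ and $0<\delta\le1/20$. We call $x$ \emph{active} if there is $\beta$ supported in $\Lambda\cap B_R(x)$ such that
\begin{equation}\label{eq:active}
\frac{\Delta\beta_x}{a_x}=\max_{y\in\bL}\frac{|\Delta\beta_y|}{a_y}=1+3\delta,\qquad\frac{|\Delta\beta_y|}{a_y}\le1-3\delta\quad\text{for }y\notin[x].
\end{equation}
Let $\mathcal A=\mathcal A(R,\delta)$ be the set of active sites.

\begin{lemma}\label{lem:activevar}
If $g$ is supported in $\mathcal A$, then $\E_\bk(\eta,g)^2\le C(R,\delta)\log^3N\,\|g\|^2$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n$ be active sites at mutual distances larger than $2R+2$. We check that Proposition~\ref{prop:criterion} applies to $X_i=\eta_{x_i}$.

For $y\in[x_i]$ write $\eta_y=c_yX_i$. By \eqref{eq:active}, $|c_y|a_{x_i}\le a_y$. The density of $X$ has the required form, with the kernels $K_i(s)=\prod_{y\in[x_i]}k_y(c_ys)$. By \eqref{eq:peak}, $\E_\bk X_i^2\le C$. By \eqref{eq:width},
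\[
K_i^\epsilon(s)\ge\widetilde K_i^\epsilon(s):=K_i(s)+c\,\one\{(1+\delta)a_{x_i}\le\epsilon s\le\tfrac32a_{x_i}\}.
\]

Condition on the values of $\vr$ outside the blocks $\Lambda\cap B_R(x_i)$. The blocks become independent. Let $z_i^\epsilon$ be the partition function of the $i$-th block, formed with the kernels at the sites of $B_{R+1}(x_i)$ and with $K_i$ replaced by $\widetilde K_i^\epsilon$. Then $z_i^\epsilon\ge z_i^0$. Using the values of $\eta$ on the block as coordinates shows that $z_i^0\le C$.

By \eqref{eq:peak} and Fact~\ref{fact}(iv), with probability at least $c$ we have $|\eta_y|\le\delta a_y$ for all $y\in B_{R+1}(x_i)\cap\bL$. On this event consider the configurations $\vr\pm\beta+\xi$, where $\beta$ is as in \eqref{eq:active} and $\xi$ is supported in the block, with $|\xi|\le\delta t_0/(4d)$. They satisfy $(1+\delta)a_{x_i}\le\pm X_i\le\frac32a_{x_i}$, and $|\eta_y|\le(1-\delta)a_y$ at all sites of $B_{R+1}(x_i)\setminus[x_i]$. So $z_i^{\pm1}-z_i^0\ge c$ on this event. Consequently $\E_\bk\log(z_i^{\pm1}/z_i^0)\ge\gamma$ for a constant $\gamma>0$.

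Let $\widetilde\E$ refer to the following measure: sample the values outside the blocks from $\prob_\bk$, and then sample each block using $\widetilde K_i^{\epsilon_i}$. Jensen's inequality gives
\[
\log\frac{Z^\epsilon(y,t)}Z\ge\sum_i\E_\bk\log\frac{z_i^{\epsilon_i}}{z_i^0}+\widetilde\E\Big[(y,X)-\frac t2\|X\|^2\Big].
\]
If $\epsilon_i=0$, the law of $X_i$ is unchanged, so $\widetilde\E X_i=0$. In every case $\widetilde\E X_i^2\le\E_\bk X_i^2+(3t_1/2)^2$. This proves \eqref{eq:gain}.

Splitting $\mathcal A$ into boundedly many separated sets, we get $\E_\bk(\eta,g)^2\le C\log^2N\,|\operatorname{supp}g|\max g^2$ for all $g$ supported in $\mathcal A$. Now split $g$ into $O(\log N)$ dyadic level sets of $|g|$ and a remainder on which $|g|\le N^{-d}\max|g|$. The triangle and Cauchy--Schwarz inequalities finish the proof.
\end{proof}

The next lemma shows that there are many active sites. It matters that its factor $2$ does not depend on $\ell$.

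\begin{lemma}\label{lem:norming}
For every integer $\ell\ge1$ there are $R$ and $\delta$, depending only on $\ell,d,t_0,t_1$, with the following property. If $\beta$ is supported in $\Lambda\cap B_\ell(x)$ for some $x$, then
\[
\max_{y\in\bL}|\Delta\beta_y|/a_y\le2\max_{y\in\mathcal A}|\Delta\beta_y|/a_y .
\]
\end{lemma}

\begin{proof}
Normalise the left-hand side to $1$. Let $\xi$ have independent entries on $\Lambda\cap B_{\ell+2}(x)$, uniform on $[-t_0/(20d),t_0/(20d)]$, and put $n_y=|\Delta(\beta+\xi)_y|/a_y$. Then $n_y$ is within $1/5$ of $|\Delta\beta_y|/a_y$. In particular $4/5\le\max n_y\le6/5$, and $n_y\le1/5$ outside $B_{\ell+1}(x)$.

Let $y,y'\in B_{\ell+1}(x)\cap\bL$ lie in different classes. The corresponding forms have bounded integer coefficients and are not proportional. So each of the forms $\Delta\xi_y/a_y\pm\Delta\xi_{y'}/a_{y'}$ has a coefficient of size at least $c$, and $\prob(|n_y-n_{y'}|\le10\delta)\le C\delta$.

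For $\delta=c\ell^{-2d}$, a union bound provides a $\xi$ for which all these gaps exceed $10\delta$. Let $y$ maximise $n_y$. A multiple of $\beta+\xi$ shows that $y$ is active, with $R=2\ell+3$. Moreover $|\Delta\beta_y|/a_y\ge3/5$.
\end{proof}

\subsection{Proof of the variance bound (Theorem~\ref{thm:var})}
Let $\mathcal E=\{\Delta\beta:\beta\in\R^\Lambda\}\subset\R^{\bL}$.

\begin{lemma}\label{lem:coercive}
One can choose $R$ and $\delta$, independently of $N$, so that $\|b\|\le C\|b\one_{\mathcal A}\|$ for all $b\in\mathcal E$.
\end{lemma}

\begin{proof}
Fix a smooth cutoff $0\le\chi\le1$ supported in $[-1,1]^d$ and equal to $1$ on $[-1/2,1/2]^d$. By \eqref{eq:green}, for $r\ge4$ the function $\beta=\chi((\cdot-x)/r)\,\Gamma(\cdot-x)$ satisfies
\begin{equation}\label{eq:cutgreen}
\Delta\beta_x=1,\qquad|\Delta\beta_y|\le Cr^{-d}\log r\quad\text{for }y\ne x .
\end{equation}
Fix a large $r_0$, let $\ell\ge r_0$, and take $R,\delta$ from Lemma~\ref{lem:norming}. That lemma and \eqref{eq:cutgreen} show that $x$ is active whenever $B_{r_0}(x)\subset\Lambda$. So the set $\mathcal I=\bL\setminus\mathcal A$ lies in a boundary layer of fixed thickness. Since $D$ is Lipschitz,
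\begin{equation}\label{eq:layer}
|\mathcal I\cap B_r(y)|\le Cr^{d-1}\qquad\text{for all $y$ and all $r\ge1$.}
\end{equation}
Until $\ell$ is fixed below, constants do not depend on it.

Let $b=\Delta\beta\in\mathcal E$, so that $\beta=\Gamma*b$, and let $x\in\mathcal I$. By the exterior cone property there is $e\in\Z^d$ with $|e|\le C\ell$ such that $B_{3\ell}(x)+je$ is disjoint from $\bL$ for $1\le j\le d+3$. For $y\in B_{\ell+2}(x)$ we have $\beta_{y+je}=0$ for these $j$, and hence
\[
\beta_y=\sum_{z\in\bL}\Big(\sum_{j=0}^{d+3}(-1)^j\binom{d+3}j\Gamma(y-z+je)\Big)b_z .
\]
We estimate the bracket by \eqref{eq:green}. When $|y-z|\ge C\ell$, we treat it as a difference of order $d+3$. Otherwise we use that $\ell\le|y-z+je|\le C\ell$ for $j\ge1$; in $d=2$ the bracket is then $O(\log(C\ell/(1+|y-z|)))$, because its coefficients sum to zero. For $y\in B_{\ell+1}(x)$ and $y'\sim y$ this gives
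\[
\frac{|\beta_y|}{\ell^2}+\frac{|\beta_{y'}-\beta_y|}\ell\le C\sum_zG(y-z)|b_z|,\qquad G(w):=\frac{(1+|w|)^{1-d}}{\ell\,(1+|w|/\ell)^{d+2}} .
\]
Apply Lemma~\ref{lem:norming} to $\chi((\cdot-x)/\ell)\beta$. By the discrete product rule,
\begin{equation}\label{eq:local}
|b_x|\le C\max_{y\in B_{\ell+1}(x)}\Big(|b_y|\one_{\mathcal A}(y)+\sum_zG(y-z)|b_z|\Big).
\end{equation}

Fix $x_0\in\bL$ and put $\varpi(z)=(1+|z-x_0|/\ell)^{-d}$. Let $M_{\mathcal I}$ and $M_{\mathcal A}$ be the maxima of $\varpi|b|$ over $\mathcal I$ and $\mathcal A$. In \eqref{eq:local} we have $\varpi(x)\le C\varpi(z)(1+|y-z|/\ell)^d$. The sum of $G(y-z)(1+|y-z|/\ell)^d$ over all $z$ is at most $C$. By \eqref{eq:layer}, its sum over $z\in\mathcal I$ is at most $C\ell^{-1}\log\ell$. Thus
\[
M_{\mathcal I}\le CM_{\mathcal A}+C\ell^{-1}\log\ell\;M_{\mathcal I}.
\]
We fix $\ell$ so large that the last term can be absorbed. Then $b_{x_0}^2\le C\sum_{y\in\mathcal A}(1+|y-x_0|)^{-2d}b_y^2$, and it remains to sum over $x_0$.
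\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $v=\E_\bk(\eta,g)^2$ and $b=\E_\bk[(\eta,g)\eta]\in\mathcal E$. Lemma~\ref{lem:activevar} gives
\[
\|b\one_{\mathcal A}\|^2=\E_\bk[(\eta,g)(\eta,b\one_{\mathcal A})]\le C\sqrt v\,(\log N)^{3/2}\|b\one_{\mathcal A}\| .
\]
By Lemma~\ref{lem:coercive}, $v=(g,b)\le C\|g\|\,\|b\one_{\mathcal A}\|\le C\|g\|\sqrt v\,(\log N)^{3/2}$.
\end{proof}

\section{Potentials which are not even}\label{sec:odd}

\subsection{Description of the result}
Since $\sum_x\eta_x=0$, adding a linear function to $V$ does not change \eqref{eq:model}. For uniformly convex $V$ it is therefore no restriction to assume that $\rho$ is centered.

\begin{theorem}\label{thm:odd}
Let $d\ge2$. Consider potentials $V\in C^2(\R)$ with $0<\inf V''\le\sup V''<\infty$ for which $\rho$ is centered.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For every such $V$, $\psi_N-\E\psi_N$ converges in distribution to $\sigma\Psi$ in $H^{-s}(\R^d)$ for $s>(d-4)/2$. In $d=2,3$ it also converges in $C^\alpha(\R^d)$ for $0\le\alpha<(4-d)/2$.
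\item Let $D=(-1,1)^d$, $\Lambda=B_{N-1}(0)$ and $V''=1+\eps\tanh$, where $\eps>0$ is small enough. Then there are $f\in C_c^\infty(\R^d)$ and $c>0$ such that $\E(\psi_N,f)\ge cN^{d/2-1}$ for all large $N$.
\end{enumerate}
In particular, in the setting of \textup{(b)}, $\psi_N$ does not converge to $\sigma\Psi$, and it is not tight if $d\ge3$.
\end{theorem}

\subsection{Proof of the scaling limit (Theorem~\ref{thm:odd}(a))}
Let $\vr',\vr''$ be independent copies of the field, and put $s=\Delta(\vr'+\vr'')/\sqrt2$. Given $s$, the field $(\vr'-\vr'')/\sqrt2$ has law $\prob_\bk$, where
\[
k_x(t)\ \propto\ \rho\Big(\frac{s_x+t}{\sqrt2}\Big)\rho\Big(\frac{s_x-t}{\sqrt2}\Big).
\]
These are kernels with $c\le(-\log k_x)''\le C$. So (K1)--(K3) hold for every $p$, with $\lambda_N=1$.

The last paragraph of the proof of Lemma~\ref{lem:mixture} applies directly to the centered log-concave density $\rho$. It shows that the law of $\Delta\vr'|_\Lambda$ is at most $\exp(CN^{d-1}\log N)\rho^{\otimes\Lambda}$. This gives (K4), where $\tau_*^2$ is the conditional variance of $(X'-X'')/\sqrt2$ given $X'+X''$, for independent $X',X''\sim\rho$. Note that $\E\tau_*^2=\sigma^2$. By Proposition~\ref{prop:general}, $(\psi_N'-\psi_N'')/\sqrt2$ converges to $\sigma\Psi$.

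For each of the norms in the statement, Jensen's inequality and Fact~\ref{fact}(ii) now give $\E\|\psi_N-\E\psi_N\|\le\E\|\psi_N'-\psi_N''\|\le C$. Tightness follows from compact embeddings. Let $Y$ be a subsequential limit of $(\psi_N-\E\psi_N,f)$, and let $Y'$ be an independent copy. Then $Y$ is centered, by Fact~\ref{fact}(ii), and $(Y-Y')/\sqrt2$ has the law of $\sigma(\Psi,f)$. By Cram\'er's decomposition theorem, so does $Y$.\qed

\subsection{Proof of the lower bound on the mean (Theorem~\ref{thm:odd}(b))}
Write $V'(t)=t+\eps A(t)$, so that $A'=\tanh$. The function $A$ is strictly convex and $1$-Lipschitz, and $\int A\rho=0$ because $\rho$ is centered. Constants below do not depend on $\eps\le1/2$.

Put $m_x=\E\eta_x$ and $w_x=\E A(\eta_x)$. Integration by parts in $\vr$ shows that $m+\eps w$ is orthogonal to $\mathcal E$. Since $m\in\mathcal E$,
\begin{equation}\label{eq:mean}
m=-\eps P_{\mathcal E}w,
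\end{equation}
where $P_{\mathcal E}$ is the orthogonal projection of $\R^{\bL}$ onto $\mathcal E$. Define
\[
\theta_x=\min\Big\{\sum_{y\ne x}b_y^2:b\in\mathcal E,\ b_x=1\Big\},\qquad q_x=\frac{\theta_x}{1+\theta_x}=1-(P_{\mathcal E})_{xx},
\]
and $r_x=1+\operatorname{dist}(x,\Z^d\setminus\Lambda)$. We bound $\theta_x$ by \eqref{eq:cutgreen} or, near the boundary, by taking $b$ proportional to $\Delta\one_{\{y\}}$ for a nearby $y\in\Lambda$. Taking also the trace of $P_{\mathcal E}$, we find
\begin{equation}\label{eq:theta}
\theta_x\le Cr_x^{-3/2},\qquad\sum_xq_x=|\partial\Lambda| .
\end{equation}

Let $X_a$ be distributed as the exponential tilt of $\rho$ with mean $a$, and put $F(a)=\E A(X_a)$. Then $F(0)=0$. The tilts have variances in $[2/3,2]$ and bounded central moments, so $|F'|+|F''|\le C$.

\begin{lemma}\label{lem:gap}
The numbers $\gamma_x=F(m_x)-w_x$ satisfy $0\le\gamma_x\le C\theta_x$. If $q_x\ge q_0>0$, $|m_x|\le1$ and $\eps\le q_0/6$, then $\gamma_x\ge c(q_0)>0$.
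\end{lemma}

\begin{proof}
We drop the index $x$. The density of $\eta$ is proportional to $\e^{-V-U}$, where $(1-\eps)\theta\le U''\le(1+\eps)\theta$. The lower bound follows from Pr\'ekopa's theorem, because $\sum_{y\ne x}V(\eta_y)-(1-\eps)\theta\eta_x^2/2$ is convex on $\mathcal E$. The upper bound follows by differentiating twice along the minimiser in the definition of $\theta$.

The variables $\eta$ and $X_m$ have the same mean, and the ratio of their densities is log-concave, so it exceeds $1$ on an interval. Hence $\eta$ is smaller than $X_m$ in the convex order, that is, $\Xi(t):=\E(X_m-t)_+-\E(\eta-t)_+\ge0$. Moreover $\gamma=\int A''\,\Xi$ and $\Xi(t)\le C\e^{-c|t-m|}$. The Cram\'er--Rao and Brascamp--Lieb inequalities give
\[
2\int\Xi=\var X_m-\var\eta\ge\frac1{1+\eps}-\frac{1-q}{1-\eps}\ge q-3\eps .
\]
Since $A''=\cosh^{-2}>0$, both lower bounds on $\gamma$ follow.

For the upper bound, let $\widetilde U(t)=U(t)-U'(m)t$. For $\lambda\in[0,1]$ let $Y_\lambda$ have density proportional to $\exp(-V(t)-U'(m)t-\lambda\widetilde U(t))$. Then $Y_1$ has the law of $\eta$, and the law of $Y_0$ is a tilt of $\rho$. Since $|\widetilde U'(t)|\le2\theta|t-m|$, Fact~\ref{fact}(i) gives, for $1$-Lipschitz $f$,
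\[
\Big|\frac{\mathrm d}{\mathrm d\lambda}\E f(Y_\lambda)\Big|=\big|\mathbf{Cov}(f(Y_\lambda),\widetilde U(Y_\lambda))\big|\le C\theta\,(1+|\E Y_\lambda-m|).
\]
With $f(t)=t$, Gronwall's lemma yields $|\E Y_\lambda-m|\le C\theta$. With $f=A$ we then get $w=F(\E Y_0)+O(\theta)=F(m)+O(\theta)$.
\end{proof}

By \eqref{eq:mean} and Lemma~\ref{lem:gap}, $\|m\|\le C\eps(\|m\|+\|\theta\|)$. For small $\eps$, \eqref{eq:theta} therefore gives
\begin{equation}\label{eq:msmall}
\|m\|^2\le C\eps^2N^{d-1}.
\end{equation}
Let $v=\Delta\prod_i(1-z_i^2)^2$. On $\partial D$ this function is non-negative, and it is positive on the open faces. The polynomial
\[
u_N(x)=N^2\prod_i\Big(1-\frac{x_i^2}{N^2}\Big)\Big(1-\frac{x_i^2}{(N+1)^2}\Big)
\]
vanishes on the first two layers outside $\Lambda$. So $b:=\Delta(u_N\one_\Lambda)\in\mathcal E$ equals $v(\cdot/N)+O(1/N)$ on $\bL$. In particular $b_x\ge-Cr_x/N$.

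We claim that $(\gamma,b)\ge cN^{d-1}$. By \eqref{eq:theta}, the negative terms of this sum contribute $O(N^{d-3/2})$. Also $\sum_xq_x\one_{q_x<q_0}\le Cq_0^{1/3}N^{d-1}$. For a small fixed $q_0$ there are thus at least $|\partial\Lambda|/2$ sites with $q_x\ge q_0$, all at bounded distance from the boundary. Discard those within distance $c'N$ of two faces, and those with $|m_x|>1$. If $c'$ and $\eps$ are small, at least $|\partial\Lambda|/4$ sites remain, by \eqref{eq:msmall}. At each of them $b_x\ge c$ and $\gamma_x\ge c$. This proves the claim.

Now \eqref{eq:mean} gives
\[
(m,b)=-\eps(w,b)=\eps(\gamma,b)-\eps F'(0)(m,b)+O(\eps\|m\|^2).
\]
For small $\eps$ it follows that $(m,b)\ge c\eps N^{d-1}$. Cut $v$ off smoothly outside a neighbourhood of $\overline D$, and let $f=\Delta v$. By \eqref{eq:pair} and \eqref{eq:msmall},
\[
\E(\psi_N,f)=N^{-d/2}\big((m,b)+O(\|m\|N^{d/2-1})\big)\ge c\eps N^{d/2-1}.
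\]
This completes the proof of Theorem~\ref{thm:odd}.\qed

\appendix
\section{A local limit theorem in growing dimension}\label{app:llt}

The following lemma is proved by the classical method of exponential tilting.

\begin{lemma}\label{lem:llt}
Let $(X_x)_{x\in S}$ be independent, even, log-concave variables of unit variance. Let $F\subset\R^S$ be a subspace such that $\max_x|f_x|\le\delta\|f\|$ for all $f\in F$. Let $\mathfrak p$ be the density of $P_FX$ and $\mathfrak g$ the standard Gaussian density on $F$. If $R\to\infty$, $\dim F\le CR$ and $\delta R^2\to0$, then
\[
\sup_{\|y\|\le R}|\mathfrak p(y)/\mathfrak g(y)-1|\to0,
\]
uniformly in $S$, $F$ and the laws of the $X_x$.
\end{lemma}

\begin{proof}
Put $n=\dim F$ and $M_x(z)=\E\e^{zX_x}$. By Fact~\ref{fact}(iii) and evenness, $\log M_x(z)=z^2/2+O(|z|^4)$ for complex $|z|\le c$. Let $y\in F$ with $\|y\|\le R$. Fourier inversion for the tilted density gives
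\[
\mathfrak p(y)=(2\pi)^{-n}\int_F\e^{-\|y\|^2-i(\theta,y)}\prod_xM_x(y_x+i\theta_x)\De\theta .
\]
For $\|\theta\|\le R$ the integrand equals $\exp(-\|y\|^2/2-\|\theta\|^2/2+O(\delta^2R^4))$. This region contributes $(1+o(1))\mathfrak g(y)$.

The law of $X_x$ tilted by $y_x$ has a unimodal density bounded by $C$. It is thus a mixture of uniform laws, with at least half of the weight on intervals of length at least $c$. Its characteristic function is therefore bounded by $1-c\min(\theta^2,1)$, and also by $C/|\theta|$. So $|M_x(y_x+i\theta_x)|\le M_x(y_x)(1+c\theta_x^2)^{-1/2}$. Since $|\theta_x|\le\delta\|\theta\|$, concavity of the logarithm shows that for $\|\theta\|>R$
\[
\prod_x(1+c\theta_x^2)^{-1/2}\le(1+c\delta^2\|\theta\|^2)^{-1/(2\delta^2)}\le\e^{-c'R^2}\Big(1+\frac{c\|\theta\|^2}{4n}\Big)^{-n}.
\]
In the last step we split the exponent in two and used $1/(4\delta^2)\ge n$. Hence the region $\|\theta\|>R$ contributes at most $(Cn)^n\e^{-c'R^2}\mathfrak g(y)=o(\mathfrak g(y))$.
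\end{proof}

\end{document}
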